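\documentclass[11pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cL}{\mathcal L}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cF}{\mathcal F}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fm}{\mathfrak m}
\newcommand{\sg}{\mathsf g}
\newcommand{\sa}{\mathsf a}
\newcommand{\bu}{\mathbf u}
\newcommand{\tO}{\widetilde O}
\newcommand{\ii}{\mathrm i}
\newcommand{\ren}{\mathrm{ren}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\reg}{\mathrm{reg}}
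\newcommand{\pv}{\mathrm{p.v.}}
\newcommand{\sgn}{\operatorname{sgn}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title[Multi-cut $\beta$-ensembles with Fisher--Hartwig singularities]{Fisher--Hartwig asymptotics for $\beta$-ensembles with a multi-cut regular potential}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a Fisher--Hartwig formula, including the multiplicative constant, for log-gases on the real line at every inverse temperature $\beta>0$. The equilibrium measure may be supported on any number of intervals, and the weight may have any number of root and jump singularities in the bulk.

For $\beta=2$ these integrals are Hankel determinants, whose multi-cut asymptotics are due to Charlier, Fahs, Webb and Wong. Our theorem also sharpens their ratio asymptotics: the error is a negative power of $N$, the singularities may approach each other at any mesoscopic power of $N$, and the regular part of the weight need not be analytic.

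As applications we obtain the joint moments of real order of the characteristic polynomial of the Gaussian $\beta$-ensemble, and an extension to complex exponents near the real ones.
\end{abstract}

\maketitle

\section{Introduction and main results}

This article concerns the large $N$ behaviour of
\[
Z_N^\beta(w)=\frac1{N!}\int_{\R^N}\prod_{i<j}|\lambda_i-\lambda_j|^\beta\prod_{i=1}^N w(\lambda_i)e^{-\frac\beta2NV(\lambda_i)}d\lambda_i,\qquad \beta>0 .
\]
For $\beta=2$ this is the $N\times N$ Hankel determinant with symbol $we^{-NV}$. For general $\beta$ it is the partition function of a gas with logarithmic repulsion. The normalized integrand with $w=1$ defines a probability measure $\PP$, the $\beta$-ensemble. For $\beta=1,2,4$ it is the eigenvalue law of an invariant random matrix, and for all $\beta$ we have $Z_N^\beta(w)/Z_N^\beta(1)=\E\prod_iw(\lambda_i)$.

We take $w=F\omega$, where $F$ is smooth near the support of the equilibrium measure and
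\begin{equation}\label{omega}
\omega(x)=\prod_{j=1}^p|x-t_j|^{\alpha_j}e^{\pi v_j\sgn(t_j-x)},\qquad \alpha_j>-1,\quad v_j\in\R,
\end{equation}
has Fisher--Hartwig (FH) singularities inside that support. With $F=1$, the ratio is the joint Laplace transform, at $t_1,\dots,t_p$, of the counting function and of $\log|P_N|$, where $P_N(t)=\prod_i(t-\lambda_i)$. The known results fall into three groups.

\begin{itemize}
\item[(a)] \emph{No singularities.} For $\omega=1$ and all $\beta$, the asymptotics were found by Johansson \cite{Joh} for one cut. Several cuts, where theta functions appear, were treated by Shcherbina \cite{Shc} and by Borot and Guionnet \cite{BG}.

\item[(b)] \emph{Singularities with $\beta=2$.} The one-cut problem was solved in \cite{Kra,IK,BWW,Cha}. For the Gaussian potential, Keles \cite{Kel} allows singularities with $\alpha_j\ge0$ at mesoscopic distances. The multi-cut problem was solved by Charlier, Fahs, Webb and Wong \cite{CFWW} by Riemann--Hilbert analysis, for fixed $t_j$ and analytic $\log F$, with error $o(1)$.

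\item[(c)] \emph{Singularities with $\beta\ne2$.} On the unit circle, FH formulas were conjectured by Forrester and Frankel \cite{FF}. Their real cases have recently been proved by Chhaibi, M\'eliot, Najnudel and Nikeghbali \cite{CMNN}, using the independent Verblunsky coefficients of the circular ensemble; see also the earlier bounds in \cite{AN}. On the line there are results for even integer moments in the classical ensembles (see \cite{SF} and its references) and for the Gaussian orthogonal and symplectic ensembles \cite{Kiv}. We know of no FH formula on the line for general $\beta$ and real exponents, even for quadratic $V$.
\end{itemize}

Theorem \ref{main} below gives the formula for all $\beta>0$ and all regular potentials. We first introduce the objects that appear in it.

\subsection{Preliminary setup}

\subsubsection{Equilibrium measures}
Let $V$ be real analytic with $V(x)/\log|x|\to+\infty$ as $|x|\to\infty$. The equilibrium measure $\mu$ is the probability measure minimizing $I_V(\mu)=\iint\log|x-y|^{-1}d\mu\,d\mu+\int Vd\mu$. By \cite{DKM}, its support is a finite union $J=\bigcup_{r=1}^kJ_r$ of disjoint intervals $J_r=[a_r,b_r]$, numbered from left to right. Put $\mathcal R(z)=\prod_r(z-a_r)(z-b_r)$, and let $\mathcal R^{1/2}(z)\sim z^k$ be analytic off $J$, with upper boundary values $\ii\varrho(x)$ on $J$. There is a function $h_V$, analytic near $J$, such that the density and the Stieltjes transform of $\mu$ are
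\begin{equation}\label{eqm}
\psi=\frac{h_V\varrho}{\pi},\qquad G_\mu(z)=\int\frac{d\mu(y)}{z-y}=\frac{V'(z)}2-h_V(z)\mathcal R^{1/2}(z).
\end{equation}
The potential is \emph{$k$-cut regular} if $h_V$ has no zero on $J$ and $V(x)-2\int\log|x-y|d\mu(y)$ attains its minimum only on $J$. For $t\in J$ we let $r(t)$ be the index of the interval containing $t$.

\subsubsection{The covariance form}
For a polynomial $P$ of degree less than $k$, comparing jumps across $J$ gives
\begin{equation}\label{cauchy1}
\int_J\frac{P(y)}{z-y}\frac{dy}{\varrho(y)}=\frac{\pi P(z)}{\mathcal R^{1/2}(z)} .
\end{equation}
If $P\,dy/\varrho$ has mass zero on every $J_r$, then $P$ has $k$ zeros and so vanishes. Hence there are unique signed measures $\varpi_1,\dots,\varpi_k$ of this form with $\varpi_r(J_s)=\delta_{rs}$. Set
\[
\fc_r(f)=\int f\,d\varpi_r,\qquad \fc=(\fc_r)_{r=1}^k,\qquad Q_{rs}=\iint\log\frac1{|x-y|}d\varpi_r(x)d\varpi_s(y).
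\]
For smooth $f$ let $\tilde f=f-\fc_r(f)$ on $J_r$, and define
\begin{equation}\label{defH}
H_f(x)=-\frac{\varrho(x)}{\pi^2}\int_J\frac{\tilde f(y)-\tilde f(x)}{y-x}\frac{dy}{\varrho(y)},\qquad
\cL(f,g)=-\frac12\int_JH_f\,g'\,dx=\frac12\int_Jg\,dH_f .
\end{equation}
Since $\int_J\tilde f(y)y^mdy/\varrho(y)=0$ for $m<k$, another comparison of jumps gives
\begin{equation}\label{cauchy2}
\int_J\frac{H_f(y)}{z-y}dy=\frac{\mathcal R^{1/2}(z)}\pi\int_J\frac{\tilde f(y)}{y-z}\frac{dy}{\varrho(y)} .
\end{equation}
Averaging boundary values shows that the potential $U_f(z)=\int\log|z-y|^{-1}dH_f(y)$ equals $\tilde f$ on $J$. The measure $dH_f$ has mass zero on each $J_r$. Therefore $\cL$ is symmetric, and
\begin{equation}\label{dirichlet}
\cL(f,f)=\frac1{4\pi}\int_{\mathbb C}|\nabla U_f|^2 .
\end{equation}

If $f$ and $g$ are supported in a fixed compact subset of the interior of $J$, then \eqref{defH} gives
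\begin{equation}\label{flat}
\cL(f,g)=\cL_0(f,g)+\iint\mathsf k(x,y)f(x)g(y)dxdy,\qquad \cL_0(f,g)=-\frac1{2\pi^2}\iint\frac{f(x)g(y)}{(x-y)^2}dxdy,
\end{equation}
where $\mathsf k$ is smooth and the last integral is a Hadamard finite part. Consequently $\cL$ extends, by mollification, to pairs of functions with logarithmic and jump singularities at distinct interior points of $J$.

Put $\mathsf l_t(x)=\log|x-t|$ and $\mathsf s_t(x)=\pi\sgn(t-x)$, with $\sgn0=0$. Then
\begin{equation}\label{pairings}
\cL(f,\mathsf l_t)=\tfrac12\big(\fc_{r(t)}(f)-f(t)\big),\qquad \cL(f,\mathsf s_t)=\pi H_f(t),\qquad \fc_r(\mathsf l_t)=-Q_{r,r(t)} .
\end{equation}
We also need the linear functional
\begin{equation}\label{mean}
\fm(f)=-\frac12\int_JH_f\frac{\psi'}\psi\,dx=\cL(\log|h_V|,f)+\frac14\sum_{r=1}^k\big(2\fc_r(f)-f(a_r)-f(b_r)\big).
\end{equation}
The second expression follows from \eqref{eqm} and the first formula in \eqref{pairings}.

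\subsubsection{Theta functions}
For $\bu\in\mathbb C^k$ let
\[
\vartheta_N(\bu)=\sum_{\delta}\exp\Big(-\frac\beta2\delta^TQ\delta+\Big(\frac\beta2-1\Big)\delta\cdot\fc(\log\psi)+\delta\cdot\bu\Big).
\]
The sum runs over $\delta=(n_r-N\mu(J_r))_{r=1}^k$ with $n\in\Z^k$ and $\sum n_r=N$. The matrix $Q$ is positive definite on vectors of sum zero, so this is a Riemann theta function of genus $k-1$ with $N$-dependent characteristic. For $k=1$ it equals $1$.

\subsection{Main results: Fisher--Hartwig singularities}
The exactly solvable example is a single singularity on the circle. Let $\E_\T$ refer to the circular ensemble, whose density on $(-\pi,\pi)^N$ is proportional to $\prod_{i<j}|e^{\ii\lambda_i}-e^{\ii\lambda_j}|^\beta$. Let $g_\T(x)=\alpha\log|1-e^{\ii x}|+v(x-\pi\sgn x)$. The Morris integral \cite[(1.17)--(1.18)]{FW} and Stirling's formula give
\begin{equation}\label{morris}
\E_\T\, e^{\sum_i g_\T(\lambda_i)}=\prod_{n=0}^{N-1}\frac{\Gamma(1+\frac{\beta n}2)\Gamma(1+\alpha+\frac{\beta n}2)}{\Gamma(1+\frac\alpha2+\ii v+\frac{\beta n}2)\Gamma(1+\frac\alpha2-\ii v+\frac{\beta n}2)}
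=C_\beta(\alpha,v)N^{\Delta}\big(1+O(N^{-1})\big),
\end{equation}
where $\Delta=(\alpha^2+4v^2)/(2\beta)$. This defines the constant $C_\beta(\alpha,v)>0$. In terms of the Barnes function, $C_2(\alpha,v)=|G(1+\frac\alpha2+\ii v)|^2/G(1+\alpha)$.

On the line, let $g=f+\log\omega$ and $\Delta_j=(\alpha_j^2+4v_j^2)/(2\beta)$. The quantity $\cL(g,g)$ diverges, and we replace it by its finite part
\begin{equation}\label{ren}
\cL^\ren(g)=\lim_{\epsilon\downarrow0}\Big[\cL\big(g,g(\cdot-\epsilon)\big)+\beta\sum_j\Delta_j\log\epsilon\Big].
\end{equation}
With $r_j=r(t_j)$, the identities \eqref{pairings} make this explicit:
\begin{align*}
\cL^\ren(g)={}&\cL(f,f)+\sum_j\Big[\alpha_j\big(\fc_{r_j}(f)-f(t_j)\big)+2\pi v_jH_f(t_j)\Big]-\sum_{i<j}\alpha_i\alpha_j\log|t_i-t_j|\\
&+\sum_{i,j}\Big[-\tfrac12\alpha_i\alpha_jQ_{r_ir_j}+\alpha_iv_j\big(\fc_{r_i}(\mathsf s_{t_j})-\mathsf s_{t_j}(t_i)\big)+v_iv_j\mathcal G_{ij}\Big].
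\end{align*}
Here $\mathcal G_{ij}=\pi H_{\mathsf s_{t_i}}(t_j)$ for $i\ne j$, and $\mathcal G_{jj}=\lim_{t\to t_j}[\pi H_{\mathsf s_{t_j}}(t)+2\log|t-t_j|]$.

\subsubsection*{Assumptions on $F$}
Fix $\kappa\in(0,1)$, constants $C_0,C_1,\dots$, and a union $B_0$ of $k$ disjoint bounded open intervals, the $r$th of which contains $J_r$. The measurable function $F$ may depend on $N$. We assume:
\begin{itemize}
\item[(a)] $0\le F\le C_0e^{C_0|V|}$ outside $B_0$;
\item[(b)] $F=e^f$ on $B_0$, where $f$ is real and smooth, $|f(a_r)|\le C_0$ for all $r$, and
\[
|f^{(m)}(x)|\le C_m\big(N^{-1+\kappa}+\min_j|x-t_j|\big)^{-m},\qquad m\ge1.
\]
\end{itemize}
Any fixed $f$ that is smooth near $J$ satisfies (b) for a suitable $B_0$. Since $\alpha_j=v_j=0$ is allowed, (b) also covers functions varying on mesoscopic scales near finitely many points.

\begin{theorem}\label{main}
Let $\beta>0$ and let $V$ be $k$-cut regular, $k\ge1$. Fix $p\ge1$, $\kappa\in(0,1)$, a compact subset $I_0$ of the interior of $J$, and a compact set $\mathcal K\subset(-1,\infty)\times\R$. There is $c>0$ such that, with $g=f+\log\omega$,
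\begin{equation}\label{mainformula}
\begin{aligned}
\frac{Z_N^\beta(F\omega)}{Z_N^\beta(1)}={}&e^{N\int g\,d\mu}\,\frac{\vartheta_N(\fc(g))}{\vartheta_N(0)}\,\exp\Big[\frac1\beta\cL^\ren(g)+\Big(1-\frac2\beta\Big)\fm(g)\Big]\\
&\times\prod_{j=1}^pC_\beta(\alpha_j,v_j)\big(2\pi N\psi(t_j)\big)^{\Delta_j}\,\big(1+O(N^{-c})\big)
\end{aligned}
\end{equation}
as $N\to\infty$. The estimate is uniform over $(\alpha_j,v_j)\in\mathcal K$, over $t_j\in I_0$ with $|t_i-t_j|\ge N^{-1+\kappa}$ for $i\neq j$, and over $F$ satisfying \textup{(a)} and \textup{(b)}.
\end{theorem}

\begin{remark}
The FH theorem of \cite{CFWW} is the case of $\beta=2$, fixed $t_j$ and fixed analytic $f$, with error $o(1)$. Their jump parameters are $-\ii v_j$, and their constant is written in terms of the Riemann surface of $\mathcal R^{1/2}$. Our proof does not use their result.

We have not optimized $c$. For $\beta=2$, $k=1$ and fixed analytic data, \cite{Cha} has a sharper error. We also do not treat the denominator $Z_N^\beta(1)$, which is expanded in \cite{Shc,BG} and whose constant term is evaluated for $\beta=2$ in \cite{CFWW}.
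\end{remark}

\subsection{Applications: Gaussian ensembles and complex exponents}
For $V(x)=2x^2$ we have $\psi(t)=\frac2\pi\sqrt{1-t^2}$, $Q_{11}=\log2$ and $\fm(\mathsf l_t)=-\frac12\log(2\sqrt{1-t^2})$. Substituting these values extends Krasovsky's formula \cite{Kra} to all $\beta$.

\begin{corollary}\label{gauss}
Let $V(x)=2x^2$ and $\beta>0$. For fixed $\alpha_j>-1$ and distinct $t_j\in(-1,1)$,
\begin{multline*}
\E\prod_{j=1}^p|P_N(t_j)|^{\alpha_j}=2^{-(\sum_j\alpha_j)^2/(2\beta)}\prod_{i<j}|t_i-t_j|^{-\alpha_i\alpha_j/\beta}\prod_{j=1}^pC_\beta(\alpha_j,0)\,e^{N\alpha_j(t_j^2-\frac12-\log2)}\\
\times\prod_{j=1}^p\Big(4N\sqrt{1-t_j^2}\Big)^{\frac{\alpha_j^2}{2\beta}}\Big(2\sqrt{1-t_j^2}\Big)^{\alpha_j(\frac1\beta-\frac12)}\big(1+O(N^{-c})\big).
\end{multline*}
\end{corollary}

As a check, the recursion for the tridiagonal model \cite{DE} shows that $(4N)^N\E P_N(0)^2/N!$ is the coefficient of $z^N$ in $(1-z)^{-2/\beta-1/2}(1+z)^{-1/2}$. Hence $\E P_N(0)^2\sim\sqrt\pi N^{2/\beta}(4e)^{-N}/\Gamma(\frac2\beta+\frac12)$. This agrees with the corollary, since $C_\beta(2,0)=\Gamma(2/\beta)/\Gamma(4/\beta)$.

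The power saving also lets us go beyond positive weights.

\begin{corollary}
Fix $F$ and distinct $t_j$ in the interior of $J$. Every real point $(\alpha_j,v_j)_{j=1}^p$ with $\alpha_j>-1$ has a neighbourhood in $\mathbb C^{2p}$, independent of $N$, on which \eqref{mainformula} holds uniformly for some $c>0$.
\end{corollary}

\begin{proof}
We argue as in \cite[Lemma 1]{Shc}. On a small ball, $\vartheta_N(\fc(g))$ is bounded away from zero uniformly in $N$, because it depends on $N$ only through the numbers $N\mu(J_r)$ modulo $1$. So the relative error in \eqref{mainformula} is holomorphic on the ball. It is $O(N^C)$ there, by the theorem applied to the real parts, and $O(N^{-c})$ at real points. Apply the two-constants theorem in the complex line through $\Re z$ with direction $\Im z$. This gives the bound $O(N^{-c/2})$ for all $z$ in a smaller ball.
\end{proof}

\subsection{Methods: a literature overview}
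Several ingredients of the proof have precedents.
\begin{itemize}
\item Bourgade and Falconet \cite{BF} proved FH asymptotics for $\beta=2$ by splitting a singularity into a local and a regular part and calibrating the local part with a Selberg-type integral. We follow that plan.
\item The change of variables which removes the regular part comes from \cite{Joh,Shc2,BFG,BLS}.
\item Lemma \ref{locallaw} is a variant of the local law of Bourgade, Mody and Pain \cite{BMP}, and is proved by their method.
\item Comparing log-gases conditioned on the particles outside a window is the approach to universality of \cite{BEY,EY}. A maximum principle was used for a related purpose in \cite{Bou}.
\item The observation that local statistics at a fixed energy feel the rest of the system through a shift, given by a mesoscopic linear statistic, is from \cite{BEYY}.
\end{itemize}
To our knowledge, two steps are new. The first is the comparison in Section \ref{sec:comparison}, which combines Holley's inequality with an explicit barrier and gives a power rate for every $\beta>0$. The second is the entropy argument for the singular moments in Section \ref{sec:moments}.

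\subsection{Outline of the remainder of the article}
Section \ref{sec:overview} deduces Theorem \ref{main} from three propositions. Sections \ref{sec:transport} and \ref{sec:apriori} contain the change of variables and the a priori estimates. The first two propositions are proved in Sections \ref{sec:moments} and \ref{sec:removal}, and the third in Sections \ref{sec:comparison} and \ref{sec:factor}.

\section{Localization and overview of the proof}\label{sec:overview}

\subsection{Conventions}
Throughout, $N$ is large and the constants $c,C>0$ may change from line to line. Write
\[
\nu=\sum_i\delta_{\lambda_i}-N\mu,\qquad D\phi(x,y)=\frac{\phi(x)-\phi(y)}{x-y},\qquad R=\log^6N.
\]
Fix a small closed neighbourhood $B=\bigcup_rB_r$ of $J$. Fix smooth cutoffs $0\le\chi_r\le1$, equal to $1$ on $B_r$, with disjoint supports contained in a part of $B_0$ where \eqref{eqm} holds and $h_V\ne0$. Put $\delta=(\nu(\chi_r))_{r=1}^k$. Fix also compact sets $I_0\subset I_1\subset I_2\subset J$, each in the interior of the next.

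We first modify the data away from $J$. Take $L_0$ so large that $V\ge8\log|x|$ for $|x|\ge L_0$. Let $\hat V$ equal $V$ on $[-L_0,L_0]$, equal $4\log|x|$ for $|x|\ge L_0+1$, and be a smooth convex combination of the two in between. For large $L_0$, the potential $\hat V\le V$ has the same equilibrium measure as $V$ and is still regular.

By assumption (a), we can extend $g|_B$ to a compactly supported function $\hat g$, with uniformly bounded derivatives outside $B$, such that $F\omega e^{-\beta NV/2}\le e^{\hat g-\beta N\hat V/2}$. Then $Z_N^\beta(F\omega)$ lies between the integrals for $(\hat V,\hat g)$ over $B^N$ and over $\R^N$. The same holds for $Z_N^\beta(1)$ with $\hat g=0$. These two integrals have the same asymptotics, by Proposition \ref{removal} and Lemma \ref{known}(a). So we drop the hats and study $\E e^{\nu(g)}$. All derivatives of $V$ are now bounded.

On the circle we use the same notation with $V=0$, $\psi=1/(2\pi)$, $\delta=0$, $p=1$, $t_1=0$ and $g=g_\T$.

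\subsection{Three propositions}
Let $\ell=N^\varepsilon$, where $0<\varepsilon\le\kappa/4$ will be chosen small. Fix a smooth even cutoff $0\le\chi\le1$, supported in $[-1,1]$ and equal to $1$ near $0$. Define
\begin{gather*}
\sg_j(u)=\chi(u)\big(\alpha_j\log|u|-\pi v_j\sgn u\big),\qquad \eta_j=\frac\ell{N\psi(t_j)},\\
g^\loc=\sum_j\sg_j\Big(\frac{\cdot-t_j}{\eta_j}\Big),\qquad g^\reg=g-g^\loc .
\end{gather*}
Let $x^t=(N\psi(t)(\lambda_i-t))_i$ be the configuration rescaled around $t$. The local factors are
\[
\Phi_j(t)=\exp\Big(\sum_i\sg_j(x_i^t/\ell)-\ell\int_\R\sg_j\Big).
\]
Since $\psi$ is smooth in the bulk,
\begin{equation}\label{centering}
\log\Phi_j(t)=\nu\big(\sg_j(N\psi(t)(\cdot-t)/\ell)\big)+O(\ell^2/N).
\end{equation}
Finally, let $\mathsf e_j$ be the finite part \eqref{ren} of $\cL_0(\sg_j,\sg_j)$. It depends only on $\alpha_j$, $v_j$ and $\chi$.

In the following statements, $t_j'$ are deterministic points with $|t_j'-t_j|\le R/N$.

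\begin{proposition}\label{moments}
There are $q>1$ and $C_*$, independent of $\varepsilon$, such that $\E\prod_{j\in\mathcal J}\Phi_j(t_j')^q\le\ell^{C_*}$ for all $\mathcal J\subset\{1,\dots,p\}$. Moreover $\PP(\min_i|x_i^{t_j'}|\le\tau)\le C\tau$ for $\tau>0$.
\end{proposition}

\begin{proposition}\label{removal}
For suitable $t_j'$,
\begin{multline}\label{removaleq}
\E e^{\nu(g)}=e^{\frac1\beta\cL^\ren(g)+(1-\frac2\beta)\fm(g)}\prod_je^{-\mathsf e_j/\beta}\eta_j^{-\Delta_j}\\
\times\E\Big[e^{\fc(g^\reg)\cdot\delta}\prod_j\Phi_j(t_j')\Big]\big(1+O(\ell^{-1/2})\big)+O(e^{-cR}).
\end{multline}
The deterministic prefactor is $\exp O(\log^3N)$. The formula remains true if the left side is restricted to $B^N$. It also holds on the circle, with $\cL^\ren(g)$ and $\fm(g)$ replaced by $0$.
\end{proposition}

A \emph{local observable} is a function $\Psi(x)=\Theta(\sum_i\varphi(x_i))$, where $\Theta$ and $\varphi$ are $1$-Lipschitz, $|\Theta|\le1$, and $\varphi$ is supported in $[-\ell,\ell]$.

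\begin{proposition}\label{factor}
There is $\varepsilon_0=\varepsilon_0(\beta,\kappa,p)>0$ such that for $\varepsilon\le\varepsilon_0$,
\[
\E\Big[e^{\bu\cdot\delta}\prod_j\Psi_j(x^{t_j'})\Big]=\E e^{\bu\cdot\delta}\prod_j\E_\T\Psi_j(x^0)+O(N^{-\varepsilon_0}),
\]
uniformly over local observables $\Psi_j$ and over $\bu$ in a bounded subset of $\R^k$.
\end{proposition}

\subsection{Proof of Theorem \ref{main}}
Compare \eqref{morris} with Proposition \ref{removal} on the circle, where $\eta_1=2\pi\ell/N$. This gives
\begin{equation}\label{calib}
\E_\T\Phi_j(0)=C_\beta(\alpha_j,v_j)e^{\mathsf e_j/\beta}(2\pi\ell)^{\Delta_j}\big(1+O(\ell^{-1/2})\big).
\end{equation}
The power $\Phi_j^q$ is the local factor for the parameters $(q\alpha_j,qv_j)$. Hence \eqref{calib} and rotation invariance show that Proposition \ref{moments} holds on the circle too.

Next we truncate. Replace $x\mapsto\sg_j(x/\ell)$ on $[-\tau,\tau]$ by its linear interpolant, keeping the constant $\ell\int\sg_j$ unchanged. Let $\Psi_j$ be the minimum of the resulting factor and a level $A\ge1$. Then $\Psi_j$ is $CA/\tau$ times a local observable.

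Let $\mathcal B_1$ be the event that some $|x_i^{t_j'}|\le\tau$, and $\mathcal B_2$ the event that some $\Phi_j>A$. We have
\[
\Big|\prod_j\Phi_j-\prod_j\Psi_j\Big|\le\mathbf 1_{\mathcal B_1\cup\mathcal B_2}\prod_j\Phi_j+A^p\mathbf 1_{\mathcal B_1}.
\]
All exponential moments of $\delta$ are bounded, by Lemma \ref{known}(b). Proposition \ref{moments} and the inequalities of H\"older and Markov now give
\[
\E\Big[e^{\bu\cdot\delta}\Big|\prod_j\Phi_j-\prod_j\Psi_j\Big|\Big]\le C\ell^{C_*}(\tau+\ell^{C_*}/A)^c+CA^p\tau^{1/2}.
\]
The same bound holds for each single factor on the circle. Choose $A$, and then $1/\tau$, to be large powers of $\ell$, with exponents independent of $\varepsilon$, so that the bound is $O(1/\ell)$. Then fix $\varepsilon\le\varepsilon_0$ so small that $(A/\tau)^pN^{-\varepsilon_0}\le1/\ell$.

By Jensen's inequality $\E_\T\Phi_j(0)\ge1$, so these additive errors are also relative errors. Proposition \ref{factor} and Lemma \ref{known}(b) yield
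\[
\E\Big[e^{\bu\cdot\delta}\prod_j\Phi_j(t_j')\Big]=\frac{\vartheta_N(\bu)}{\vartheta_N(0)}\prod_j\E_\T\Phi_j(0)\,\big(1+O(N^{-c})\big).
\]
Take $\bu=\fc(g^\reg)=\fc(g)+O(\ell/N)$, which is bounded by assumption (b). Since $\log\vartheta_N$ is Lipschitz on bounded real sets, uniformly in $N$, we may replace $\vartheta_N(\bu)$ by $\vartheta_N(\fc(g))$. Insert this and \eqref{calib} into \eqref{removaleq}. The constants $\mathsf e_j$ cancel and $2\pi\ell/\eta_j=2\pi N\psi(t_j)$. The additive error $e^{-cR}$ is negligible, and \eqref{mainformula} follows. \qed

\section{The change of variables}\label{sec:transport}

Given a scale $\eta\in[1/N,1]$ and a bounded number of centres $s_j\in I_1$, put
\[
d(x)=\min\big(1,\ \eta+\min_j|x-s_j|\big).
\]
A smooth function $\phi$ is \emph{$\eta$-tame} if $|\phi|\le C(1+\log(1/d))$ and $|\phi^{(m)}|\le C_md^{-m}$ for $m\ge1$. For example, $g^\reg$ is $(\ell/N)$-tame with centres $t_j$.

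We write $\phi=\tO(A)$ if $|\phi^{(m)}|\le C_mA(\log N)^{C_m}d^{-m}$ for all $m\ge0$. The same notation is used for numbers, and for functions of two variables with the weights $d(x)^{-m}d(y)^{-n}$. If $\phi=\tO(1)$, then
\begin{equation}\label{Dbound}
D\phi(x,y)=\tO\big((|x-y|+d(x)+d(y))^{-1}\big).
\end{equation}
To see this, write $D\phi$ as an average of $\phi'$ when $|x-y|\le\frac12\max(d(x),d(y))$, and use the Leibniz rule otherwise.

For tame $\phi$ put $\tilde\phi=\phi-\sum_r\fc_r(\phi)\chi_r$, and define
\begin{equation}\label{xi}
\xi(x)=\frac{\sum_r\chi_r(x)}{\beta\pi h_V(x)}\int_JD\tilde\phi(x,y)\frac{dy}{\varrho(y)},\qquad
\Xi\xi(x)=\int D\xi(x,y)d\mu(y)-\frac12V'(x)\xi(x).
\end{equation}
Then $\xi=\tO(1)$ and $|\xi|\le C\log^2N$. Moreover,
\begin{equation}\label{master}
\beta\xi\psi=-H_\phi\ \text{ on }J,\qquad \beta\,\Xi\xi=-\tilde\phi\ \text{ on }B .
\end{equation}
The first identity is immediate. For $x\in B\setminus J$ it gives $\beta\Xi\xi=-\beta\xi h_V\mathcal R^{1/2}+\int_J H_\phi(y)(x-y)^{-1}dy$, which equals $-\tilde\phi$ by \eqref{cauchy1} and \eqref{cauchy2}. On $J$ we have $\beta\Xi\xi=\pv\int_J H_\phi(y)(x-y)^{-1}dy=-\tilde\phi$.

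\begin{lemma}\label{transport}
Let $\phi$ be $\eta$-tame with $N\eta\ge N^c$, and let $T(x)=x+\xi(x)/N$ act on each particle. For $\mathcal O\ge0$ we have $\E[e^{\nu(\phi)}\mathcal O]=\E[e^{\mathcal A}\,\mathcal O\circ T]$, where
\[
\mathcal A=\frac1\beta\cL(\phi,\phi)+\Big(1-\frac2\beta\Big)\fm(\phi)+\nu(\phi+\beta\Xi\xi)+\rho_0+\nu(\rho_1)+\frac\beta2\iint L\,d\nu\,d\nu,
\]
and $\rho_0,\rho_1,L$ are deterministic and $\tO(1/(N\eta))$. If instead $\|\phi\|_{C^6}\le C$, the same holds with $|\rho_0|+\|\rho_1\|_\infty+\|L\|_{C^4}=O(1/N)$.
\end{lemma}

\begin{proof}
The map $T$ is a diffeomorphism. With $L=\log(1+D\xi/N)$, substitution gives
\[
\mathcal A=\frac\beta2\sum_{i,l}L(\lambda_i,\lambda_l)+\sum_i\Big[\Big(1-\frac\beta2\Big)\log T'-\frac{\beta N}2(V\circ T-V)+\phi\circ T\Big](\lambda_i)-N\int\phi\,d\mu .
\]
Write $\sum_i\delta_{\lambda_i}=N\mu+\nu$ and expand in $1/N$. By \eqref{Dbound} and $\int_Jd^{-2}\le C/\eta$, the terms that are linear and quadratic in $\nu$ are as stated.

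The Euler--Lagrange equation gives $\iint D\zeta\,d\mu\,d\mu=\int V'\zeta\,d\mu$ for smooth $\zeta$. With $\zeta=\xi$, this cancels the deterministic term of order $N$. Up to $\tO(1/(N\eta))$, what remains is
\[
-\frac\beta4\Big[\iint(D\xi)^2d\mu\,d\mu+\int V''\xi^2d\mu\Big]+\int\phi'\xi\,d\mu+\Big(1-\frac\beta2\Big)\int\xi'd\mu .
\]
Symmetrizing in $x,y$ and taking $\zeta=\xi\xi'$ shows that the bracket equals $-2\int\xi(\Xi\xi)'d\mu$. By \eqref{master} this is $\frac2\beta\int\phi'\xi\,d\mu$. Again by \eqref{master},
\[
\int\phi'\xi\,d\mu=\frac2\beta\cL(\phi,\phi),\qquad \int\xi'd\mu=-\int_J\xi\psi'dx=-\frac2\beta\fm(\phi).
\]
This proves the first claim. For the second, note that $\|\xi\|_{C^5}\le C$ and repeat the expansion.
\end{proof}

The lemma also holds on the circle, with $\fm=0$, with $\phi+\beta\Xi\xi$ constant, and with $\cL$ replaced by $\cL_\T(\phi,\phi)=\sum_n|n||\hat\phi_n|^2$. There one takes $\xi$ to be $-2/\beta$ times the conjugate function of $\phi$, and expands
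\[
L=\log\frac{\sin\frac{Tx-Ty}2}{\sin\frac{x-y}2}=\frac{\xi(x)-\xi(y)}{2N\tan\frac{x-y}2}-\frac{(\xi(x)-\xi(y))^2}{8N^2\sin^2\frac{x-y}2}+\cdots .
\]
The first term gives $\beta\Xi\xi=\hat\phi_0-\phi$. The bracket in the proof becomes $\cL_\T(\xi,\xi)=4\beta^{-2}\cL_\T(\phi,\phi)$, and the error estimates are unchanged.

We shall also use the infinitesimal form of the substitution, the loop equation. For smooth $\xi$ and $\mathcal O$, bounded together with their derivatives, integration by parts gives
\begin{equation}\label{loop}
\E[\mathcal W(\xi)\mathcal O+\partial_\xi\mathcal O]=0,\qquad \partial_\xi=\sum_i\xi(\lambda_i)\partial_{\lambda_i},
\end{equation}
where
\begin{equation}\label{W}
\begin{aligned}
\mathcal W(\xi)&=\frac\beta2\sum_{i\ne l}D\xi(\lambda_i,\lambda_l)+\sum_i\Big(\xi'-\frac{\beta N}2V'\xi\Big)(\lambda_i)\\
&=\beta N\nu(\Xi\xi)+\frac\beta2\iint D\xi\,d\nu\,d\nu+\Big(1-\frac\beta2\Big)\sum_i\xi'(\lambda_i).
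\end{aligned}
\end{equation}

\section{A priori estimates}\label{sec:apriori}

\subsection{Macroscopic estimates}
Let $Y_m=\sup\{|\nu(\phi)|:\|\phi\|_{C^m(\R)}\le1\}$ and $Y=Y_8\le Y_2$. We write $\|\cdot\|_q$ for the $L^q(\PP)$ norm. The standard concentration bound is
\begin{equation}\label{conc}
\E e^{cY_2^2}\le e^{CN\log N},\qquad\text{and hence}\qquad\|Y\|_q\le C\sqrt{q+N\log N}.
\end{equation}
We recall the argument. Replacing $-\log|x|$ by the smaller kernel $-\log|x+\ii/N|$ gives
\[
\iint_{x\ne y}\log\frac1{|x-y|}d\nu\,d\nu\ge\mathcal D^2-CN\log N,\qquad \mathcal D^2=\int_0^\infty e^{-s/N}|\hat\nu(s)|^2\frac{ds}s .
\]
Jensen's inequality gives $N!Z_N^\beta(1)\ge e^{-\frac\beta2N^2I_V(\mu)-CN}$. With the Euler--Lagrange inequality, these imply $\E e^{\beta\mathcal D^2/2}\le e^{CN\log N}$. Finally $Y_2\le C(1+\mathcal D)$. Indeed, Fourier inversion handles $\phi\sum_r\chi_r$, and the rest of $\phi$ contributes at most $|\nu(\sum_r\chi_r)|$.

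The next lemma is our only input from the multi-cut literature.

\begin{lemma}[\cite{BG,Shc}]\label{known}
\textup{(a)} For any neighbourhood of $J$, the probability that some particle lies outside it is at most $e^{-cN}$.

\textup{(b)} Uniformly for bounded $\bu\in\R^k$, we have $\E e^{\bu\cdot\delta}=\dfrac{\vartheta_N(\bu)}{\vartheta_N(0)}\big(1+O(N^{-c})\big)$.
\end{lemma}

Part (a) is the large deviation bound for outliers; see \cite[Section 3]{BG} or \cite[Section 3]{Shc}.

For (b), let $\mu_\epsilon=\psi_\epsilon dx$ minimize $I_V$ among measures with mass $\epsilon_r$ on $B_r$. Theorem 1.4 of \cite{BG} and the formulas following it state that, for $\epsilon$ near $(\mu(J_r))_r$, the probability of finding $N\epsilon_r$ particles in each $B_r$ is proportional to
\[
\exp\Big(-\frac\beta2N^2I_V(\mu_\epsilon)+\Big(\frac\beta2-1\Big)N\int\log\psi_\epsilon\,d\mu_\epsilon+F_0(\epsilon)+O(N^{-1})\Big),
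\]
with all three coefficients smooth in $\epsilon$. The first variation of $\mu_\epsilon$ is $\sum_r\varpi_rd\epsilon_r$, so Taylor expansion gives the summands of $\vartheta_N(0)$. This is the theta function of \cite[Theorem 2]{Shc}, where our $Q$ is called $\mathcal Q^{-1}$. All other configurations contribute $O(e^{-cN})$ to $\E e^{\bu\cdot\delta}$, by (a) and \eqref{conc}.

\begin{lemma}\label{macro}
For every $s>0$ we have $\E e^{sY}\le N^{C_s}$.
\end{lemma}

\begin{proof}
Let $n_{\rm out}\le CY_2$ be the number of particles outside $B$. Its exponential moments are bounded, by Lemma \ref{known}(a) and \eqref{conc}. If $\|\phi\|_{C^6}\le s$, then Lemma \ref{transport} and \eqref{master} give
\[
\E e^{\nu(\phi)}\le\E\exp\big[C_s\big(1+|\delta|+n_{\rm out}+Y_2^2/N\big)\big].
\]
This is at most $N^{C_s}$, by H\"older's inequality, Lemma \ref{known}(b), and Jensen's inequality applied to \eqref{conc}.

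Expanding a $C^8$ function in a Fourier series near $B$ shows that
\[
Y\le Cn_{\rm out}+C\sum_n(1+|n|)^{-2}|\nu(\phi_n)|
\]
for fixed real functions with $\|\phi_n\|_{C^6}\le1$. The lemma follows by convexity.
\end{proof}

\subsection{The local law}
Put $\Sigma(z)=\sum_i(z-\lambda_i)^{-1}$ and $S=\Sigma-NG_\mu$.

\begin{lemma}\label{locallaw}
Let $z=x+\ii y$, with $x$ in a compact subset of the interior of $J$ and $0<y\le c$. For all $q\ge1$,
\[
\|S(z)\|_q\le C\Big(\|Y\|_{2q}+\frac{\sqrt q}y+\frac1{Ny^2}\Big).
\]
\end{lemma}

\begin{proof}
For $\xi(\lambda)=(z-\lambda)^{-1}$, formula \eqref{W} becomes
\begin{equation}\label{Wz}
\mathcal W(\xi)=\frac\beta2\Big(S\,\Pi+N\nu\big(DV'(z,\cdot)\big)\Big)+\Big(1-\frac\beta2\Big)\sum_i\frac1{(z-\lambda_i)^2},\qquad \Pi=S+N(2G_\mu-V').
\end{equation}
Here $|\nu(DV'(z,\cdot))|\le CY$. Since $\Pi=\Sigma+N(G_\mu-V')$ and $\Im(G_\mu-V')\le-c$, we have
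\[
|\Pi|\ge cN+y\sum_i|z-\lambda_i|^{-2}.
\]
In particular $|\partial_\xi S|$, $|\partial_\xi\bar S|$ and $|\partial_\xi\Pi|$ are at most $|\Pi|/y^2$. For an even integer $q$, take $\mathcal O=\bar S|S|^{q-2}/\Pi$ in \eqref{loop}. This gives
\[
\E|S|^q\le C\,\E\Big[\Big(Y+\frac1y+\frac1{Ny^2}\Big)|S|^{q-1}\Big]+\frac{Cq}{y^2}\E|S|^{q-2}.
\]
Conclude by H\"older's inequality. For general $q$, use an even integer in $[q,2q]$.
\end{proof}

Combining the lemma with \eqref{conc}, we get
\begin{equation}\label{subg}
\E e^{c|yS(z)|^2}\le2,\qquad N^{-1}\le y\le N^{-2/3}.
\end{equation}

Call $\phi$ a \emph{bump of scale} $\eta\in[1/N,c]$ if it is supported in a bulk interval of length $C\eta$ and $|\phi^{(m)}|\le C\eta^{-m}$ for $m\le3$. Its extension $\phi_{\mathbb C}=(\phi+\ii y\phi'-y^2\phi''/2)\chi(y/\eta)$ satisfies $|\bar\partial\phi_{\mathbb C}|\le Cy^2\eta^{-3}$, and $\nu(\phi)=-\frac1\pi\int_{\mathbb C}S\,\bar\partial\phi_{\mathbb C}$. Therefore
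\begin{equation}\label{bump}
\|\nu(\phi)\|_q\le C\big(\eta\|Y\|_{2q}+\sqrt q\big).
\end{equation}

Now let $\phi$ be tame. By a partition of unity, it is the sum of a function of bounded $C^8$ norm and of $O(1)$ bumps at each dyadic scale $\eta'\ge1/N$, the latter multiplied by $O(\log(1/\eta'))$. Hence $\|\nu(\phi)\|_q\le C(\|Y\|_{2q}+\sqrt q\log^2N)$. By Lemma \ref{macro}, this is at most $\epsilon q+C_\epsilon\log^4N$ for every $\epsilon>0$. Summing the exponential series gives
\begin{equation}\label{crude}
\E e^{s|\nu(\phi)|}\le e^{C_s\log^4N}\qquad\text{for tame $\phi$ and all $s>0$.}
\end{equation}

\subsection{The good event}
Let $\cE$ be the event that all particles lie in $B$, that $Y\le R$, and that $|\nu((-\infty,x])|\le R$ for all $x\in I_2$. The indicator of $(-\infty,x]$ lies between two $(1/N)$-tame functions whose $\mu$-integrals differ by $O(1/N)$. Thus \eqref{crude} on a grid of mesh $1/N$, together with Lemmas \ref{known} and \ref{macro}, gives
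\begin{equation}\label{good}
\PP(\cE^c)\le e^{-cR}.
\end{equation}
This holds for any choice of $B$ and $I_2$, and also with $R/2$ in the definition of $\cE$. On $\cE$,
\begin{equation}\label{ongood}
\phi=\tO(A)\ \Longrightarrow\ \nu(\phi)=\tO(A),\qquad L=\tO(A)\ \Longrightarrow\ \iint L\,d\nu\,d\nu=\tO(A).
\end{equation}
Indeed, $\phi$ is the sum of a function supported in $I_2$ with total variation $\tO(A)$ and a function with $C^8$ norm $\tO(A)$. For $L$, apply this in each variable.

On the circle, $\cE$ is the event $\sup_x|\nu((-\pi,x])|\le R$. The product in \eqref{morris} with $\alpha=0$ is at most $e^{Cv^2\log N}$ for all real $v$. Also, $2\pi\nu((-\pi,x])$ is a difference of two rotated copies of the statistic appearing there with $\alpha=0$, $v=1$. So the centred counting function is sub-Gaussian with variance parameter $O(\log N)$. As tame functions have total variation $O(\log N)$, the estimates \eqref{crude}--\eqref{ongood} hold on the circle as well.

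\section{Moments of the local factors}\label{sec:moments}

Both lemmas below use the entropy inequality. If $\PP'$ has relative entropy $\cH$ with respect to $\PP$, then $\E'X\le\cH+\log\E e^X$. By \eqref{subg} and \eqref{conc}, this implies
\begin{equation}\label{entropy}
\E'|yS(z)|^2\le C(1+\cH)\quad(N^{-1}\le y\le N^{-2/3}),\qquad \E'Y^2\le C(N\log N+\cH).
\end{equation}

\subsection{The microscopic scale}
Let $n_j(\tau)=\#\{i:N|\lambda_i-t_j'|\le\tau\}$.

\begin{lemma}\label{negative}
Let $0\le a<1$ and $W=\prod_{i,j}\min(1,N|\lambda_i-t_j'|)^{-a}$. Then $\E W\le C$. Moreover $\E n_j(\tau)\le C\tau$ for $\tau\le1$, and $n_j(1)$ has bounded exponential moments of every order.
\end{lemma}

\begin{proof}
Let $d\PP'=Wd\PP/\E W$, which has finite entropy $\cH$. Fix $j$, and put $u_i=N(\lambda_i-t_j')$ and $\mathcal M=1+|S(t_j'+\ii/N)|/N$. Then
\begin{equation}\label{Mbound}
\sum_i\frac1{1+u_i^2}\le\Big|\sum_i\frac1{\ii-u_i}\Big|\le C\mathcal M .
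\end{equation}
In particular $n_j(3)\le C\mathcal M$, which with \eqref{subg} gives the last claim.

Let $\zeta$ be the odd function equal to $\tau^{a-1}u$ on $[0,\tau]$, to $u^a$ on $[\tau,1]$, and to $(2-u)_+$ on $[1,\infty)$. Integrate by parts under $\PP'$ along the field $\zeta(N(\cdot-t_j'))$. This is legitimate because $\zeta(u)|u|^{-a}$ is absolutely continuous near $0$. On $(-1,1)$ we have $\zeta'-a\zeta/u=(1-a)\tau^{a-1}\mathbf 1_{|u|<\tau}$. We obtain
\[
(1-a)\tau^{a-1}\E'n_j(\tau)=\E'\Big[n_j(2)-n_j(1)+\frac\beta2\sum_iV'(\lambda_i)\zeta(u_i)-\frac\beta2\sum_{i\ne l}D\zeta(u_i,u_l)\Big].
\]
The one-body terms are $O(\mathcal M)$. Since $D\zeta\ge-1$, pairs inside $[-3,3]$ contribute at most $C\mathcal M^2$. For $|u_i|\le2$, \eqref{Mbound} gives $\sum_{|u_l|>3}(u_i-u_l)^{-1}=O(\mathcal M)$, so the other pairs contribute $O(\mathcal M^2)$. By \eqref{entropy},
\[
\E'n_j(\tau)\le C\tau^{1-a}(1+\cH).
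\]
For $a=0$ this is the second claim.

We also have $\E'n_j(\tau)\le C\E'\mathcal M\le C\sqrt{1+\cH}$. Using the geometric mean of the two bounds,
\[
\cH+\log\E W=\E'\log W=a\sum_j\int_0^1\E'n_j(\tau)\frac{d\tau}\tau\le C(1+\cH)^{3/4}.
\]
Both terms on the left are non-negative, so both are bounded.
\end{proof}

\subsection{Intermediate scales}
For $t\in I_1$ and $\gamma$ in a bounded subset of $\mathbb C$, define
\[
\phi_{y_1,y_2}(x)=\Re\Big[\gamma\log\frac{t+\ii y_1-x}{t+\ii y_2-x}\Big],\qquad\text{so that}\qquad\nu(\phi_{y_1,y_2})=\Im\Big[\gamma\int_{y_1}^{y_2}S(t+\ii y)dy\Big].
\]

\begin{lemma}\label{meso}
If $\eta=\ell/(N\psi(t))$, then $\E e^{\nu(\phi_{1/N,\eta})}\le\ell^C$, with $C$ independent of $\varepsilon$.
\end{lemma}

\begin{proof}
Put $y_1=(\log\ell)/N$. By \eqref{subg}, $\nu(\phi_{1/N,y_1})$ has sub-Gaussian norm $O(\log\log\ell)$, so its exponential moments are $\ell^{o(1)}$. By the Cauchy--Schwarz inequality, and since $\gamma$ is arbitrary, it suffices to treat $X=\nu(\phi)$ with $\phi=\phi_{y_1,\eta}$.

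Let $d\PP'=e^Xd\PP/\E e^X$. By Jensen's inequality and \eqref{subg},
\begin{equation}\label{HX}
\E'X=\cH+\log\E e^X,\qquad \log\E e^X\ge\E X\ge-C\log\ell .
\end{equation}
Let $z=t+\ii y$ with $y_1\le y\le\eta$. The derivative $\phi'$ is a bounded linear combination of the functions $(z'-\cdot)^{-1}$ with $z'\in\{t\pm\ii y_1,t\pm\ii\eta\}$. For such $z'$,
\[
\Big|\sum_i\frac1{(z-\lambda_i)(z'-\lambda_i)}\Big|\le\frac2y\big(|\Sigma(z)|+|\Sigma(z')|\big).
\]
This follows from partial fractions if $|z-z'|\ge y/2$, and from $\sum_i|z-\lambda_i|^{-2}\le|\Sigma(z)|/y$ otherwise.

Now apply \eqref{loop} and \eqref{Wz} with $\mathcal O=e^X$, and solve for the term linear in $S$, using $|2G_\mu-V'|\ge c$. With \eqref{entropy} this gives
\[
|\E'S(z)|\le C\Big[\frac{1+\cH}{Ny^2}+\sqrt{N\log N+\cH}+\frac1y\Big(1+\frac{\sqrt{1+\cH}}{\log\ell}\Big)\Big].
\]
Integrating over $y\in[y_1,\eta]$, and using $\eta\le N^{-2/3}$, we get
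\[
\E'X\le C\Big[\frac{1+\cH}{\log\ell}+\sqrt{1+\cH}+\log\ell\Big].
\]
By \eqref{HX} it follows that $\cH\le C\log\ell$. Hence $\log\E e^X\le\E'X\le C\log\ell$.
\end{proof}

\subsection{Proof of Proposition \ref{moments}}
Take $t=t_j'$, $\gamma=\alpha_j+2\ii v_j$ and $\eta$ as in Lemma \ref{meso}. The functions $\sg_j((x-t)/y)$ and $\phi_{0+,y}(x)$ have the same singularity at $t$. Their difference is $\rho((x-t)/y)$, where $\rho$ is smooth, independent of $y$, and satisfies $\rho^{(m)}(u)=O((1+|u|)^{-1-m})$. Thus
\[
\sg_j\Big(\frac{x-t}\eta\Big)=\sg_j(N(x-t))+\phi_{1/N,\eta}(x)+\rho\Big(\frac{x-t}\eta\Big)-\rho(N(x-t)).
\]
For $y\in\{1/N,\eta\}$, the function $\rho((\cdot-t)/y)$ is a sum of bumps of scales $2^ny$ with coefficients $2^{-n}$, plus a function of $C^8$ norm $O(y)$. By \eqref{bump} and \eqref{conc}, its $\nu$-integral has bounded sub-Gaussian norm.

Choose $a\in[0,1)$ with $\alpha\ge-a$ on $\mathcal K$. The first terms satisfy
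\[
\prod_je^{\nu(\sg_j(N(\cdot-t_j')))}\le CW\prod_je^{Cn_j(1)}.
\]
Take $q>1$ with $q^2a<1$, and apply H\"older's inequality with $W$ in $L^{q^2}$. Lemmas \ref{negative} and \ref{meso} and \eqref{centering} give the moment bound. The probability bound is contained in Lemma \ref{negative}. \qed

\section{Removing the regular part}\label{sec:removal}

We prove Proposition \ref{removal}. Let $\xi$ and $T$ be associated with $\phi=g^\reg$, and put $t_j'=T^{-1}(t_j)$.

\medskip
\noindent\emph{Step 1: negligible events.} For some $q>1$, both $e^{\nu(g)}$ and $e^{\fc(\phi)\cdot\delta}\prod_j\Phi_j(t_j')$ have $L^q$ norm at most $e^{C\log^4N}$. On the line this follows from Proposition \ref{moments} and \eqref{crude}. On the circle it follows from \eqref{morris} and \eqref{crude}. Hence events of probability $e^{-cR}$ contribute $O(e^{-c'R})$ to their expectations.

This applies to the complements of $B^N$ and of $\cE$. It also applies to the complement of $T(\cE)$: since $T$ moves points by $O(N^{-1}\log^2N)$, the set $T(\cE)$ contains a good event defined with $R/2$, a smaller $B$ and a larger $I_2$.

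Apply Lemma \ref{transport} with $\mathcal O=e^{\nu(g^\loc)}\mathbf 1_{T(\cE)}$. On $\cE$, by \eqref{master} and \eqref{ongood},
\begin{equation}\label{Aongood}
\mathcal A=\frac1\beta\cL(\phi,\phi)+\Big(1-\frac2\beta\Big)\fm(\phi)+\fc(\phi)\cdot\delta+\tO(1/\ell).
\end{equation}
Also on $\cE$,
\begin{equation}\label{OT}
\log\mathcal O\circ T=\nu(g^\loc\circ T)+N\int(g^\loc\circ T-g^\loc)d\mu .
\end{equation}

\medskip
\noindent\emph{Step 2: the transported singularities.} In the variable $u=N\psi(t_j')(x-t_j')/\ell$ we have $(Tx-t_j)/\eta_j=u(1+e(u))$, where
\[
1+e(u)=\frac{\psi(t_j)}{\psi(t_j')}\Big(1+\frac{D\xi(x,t_j')}N\Big).
\]
For $|u|\le2$, both $|e|$ and $|e'|$ are $\tO(1/\ell)$. The function $\sg_j(u(1+e(u)))-\sg_j(u)$ is supported in $|u|\le2$, and near $0$ it equals $\alpha_j\log(1+e(u))$. Its total variation is therefore $\tO(1/\ell)$. With \eqref{centering}, on $\cE$ the first term of \eqref{OT} is $\sum_j\log\Phi_j(t_j')+\tO(1/\ell)$.

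Near $t_j$, the image of $\mu$ under $T$ has density $\psi-(\xi\psi)'/N+\tO(\ell^{-2})$. Since $\|g^\loc\|_{L^1}=O(\ell/N)$, the second term of \eqref{OT} is
\[
-\int g^\loc(\xi\psi)'dx+\tO(1/\ell)=\frac2\beta\cL(\phi,g^\loc)+\tO(1/\ell).
\]

\medskip
\noindent\emph{Step 3: the constant.} By bilinearity,
\[
\cL(\phi,\phi)+2\cL(\phi,g^\loc)=\cL^\ren(g)-\cL^\ren(g^\loc).
\]
Since $|H_\phi|\le C|\varrho|\log^2N$, and $|H_\phi'|\le Cd^{-1}\log^2N$ on $I_2$, the left side and $\fm(\phi)$ are $O(\log^3N)$.

We evaluate $\cL^\ren(g^\loc)$ by \eqref{flat}. The smooth kernel and the terms involving two different singularities contribute $O(\ell^2N^{-2\kappa})$. The form $\cL_0$ is invariant under dilations, so
\[
\cL^\ren(g^\loc)=\sum_j(\mathsf e_j+\beta\Delta_j\log\eta_j)+O(1/\ell).
\]
Moreover $\fm(g^\loc)=O(\ell/N)$ by \eqref{mean}. Together with \eqref{Aongood} and Step 2, this proves \eqref{removaleq}.

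The form $\cL_\T$ also differs from $\cL_0$ by a smooth kernel near $0$, so the same steps apply on the circle. There $|\hat g_\T(n)|^2=(\alpha^2/4+v^2)/n^2$ for $n\neq0$, whence $\cL_\T(g_\T,g_\T(\cdot-\epsilon))=-\beta\Delta\log|2\sin\frac\epsilon2|$. Its finite part is $0$. \qed

\section{Comparison of conditioned log-gases}\label{sec:comparison}

We show that the centre of a conditioned log-gas depends on the boundary condition only through a translation. Put
\[
K=\lfloor N^{\kappa/10}\rfloor,\qquad w=\lceil K^{2/3}\rceil,\qquad K_1=K+4w+\tfrac12,\qquad M=K^3 .
\]
Let $(y_j)_{K<|j|\le M}$ be increasing, with $|y_j-j|\le2R$. A \emph{window measure} is a probability measure $P$ on $\{y_{-K-1}<x_{-K}<\dots<x_K<y_{K+1}\}$ with density proportional to
\[
e^{U(x)}\prod_{i<l}|x_i-x_l|^\beta\prod_{i,j}|x_i-y_j|^\beta,
\]
such that $|\partial_iU|\le CK^{-2}$ and $P(\max_i|x_i-i|>2R)\le K^{-10}$.

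We use the operator $\Lambda b(x)=\pv\int_\R(b(s)-b(x))(s-x)^{-2}ds$. Its Poisson kernel for the interval $(-K_1,K_1)$ is \cite{BGR}
\[
\mathcal P(x,s)=\frac1{\pi|x-s|}\sqrt{\frac{K_1^2-x^2}{s^2-K_1^2}},\qquad|x|<K_1<|s|.
\]
That is, $\mathcal P(x,\cdot)$ is a probability density, and a bounded function outside the interval, extended inside by integration against $\mathcal P$, is annihilated by $\Lambda$ inside. The \emph{phase} of a window measure is
\[
\sa=\sum_{K_1<|j|\le M}p_j(y_j-j),\qquad p_j=\int_{j-1/2}^{j+1/2}\mathcal P(0,s)ds .
\]

\begin{lemma}\label{comparison}
Let $P,\tilde P$ be window measures with phases $\sa,\tilde\sa$. Let $\Psi$ depend only on $(x_i)_{|i|\le n_0}$, where $1\le n_0\le\sqrt K$, and be $1$-Lipschitz in each variable. Then
\[
\big|\E_{\tilde P}\Psi(x-\tilde\sa)-\E_P\Psi(x-\sa)\big|\le Cn_0RK^{-1/12}.
\]
\end{lemma}

\begin{proof}
We construct an increasing map $T=\mathrm{id}+b$ such that $T^{-1}$ sends $\tilde P$ stochastically below $P$, and such that $b$ is close to $\tilde\sa-\sa$ near the origin.

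\medskip
\noindent\emph{Step 1: the barrier.} Define $h(s)=\tilde y_j-y_j$ for $|s-j|<\frac12$ and $K_1<|j|\le M$, and $h(s)=0$ for $|s|>M+\frac12$. Extend $h$ to $(-K_1,K_1)$ by $\mathcal P$. Then $|h|\le4R$ and $h(0)=\tilde\sa-\sa$. Inside the interval, $\Lambda h=0$ and $|h^{(m)}(x)|\le C_mR(K_1-|x|)^{-m}$.

Let $\chi_K$ be a cutoff, smooth on the scale $w$, equal to $1$ for $|x|\le K+2w$ and to $0$ for $|x|\ge K+3w$. Put $\rho(x)=w+|K-|x||$. For $|x|\le K+w/4$,
\begin{equation}\label{harm}
\Lambda(\chi_Kh)(x)+\int_{|s|>K_1}\frac{h(s)ds}{(x-s)^2}=-\int_{|s|<K_1}\frac{(1-\chi_K(s))h(s)}{(x-s)^2}ds\le\frac{CRw}{\rho(x)^2}.
\end{equation}

Next write $K-x-\ii w=re^{-\ii\theta}$ with $\theta\in(0,\pi)$, and let
\[
b_*(x)=\Re\Big[e^{\ii\pi/8}\Big(\frac w{K-x-\ii w}\Big)^{1/4}\Big]=\Big(\frac wr\Big)^{1/4}\cos\Big(\frac\theta4+\frac\pi8\Big).
\]
The function in brackets is bounded and analytic in the upper half-plane. Since $\Lambda$ is $\pi$ times the vertical derivative of the harmonic extension,
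\[
\Lambda b_*(x)=-\frac\pi4w^{1/4}r^{-5/4}\sin\Big(\frac{5\theta}4+\frac\pi8\Big).
\]
For $x\le K+w/4$ we have $\theta\le3\pi/5$, so the sine is at least $\sin\frac\pi8$. Thus $b_0(x)=b_*(x)+b_*(-x)$ satisfies
\begin{equation}\label{barrier}
b_0\asymp(w/\rho)^{1/4}\ \text{ on }\R,\qquad \Lambda b_0\le-cw^{1/4}\rho^{-5/4}\ \text{ for }|x|\le K+w/4 .
\end{equation}

Set $b=\chi_Kh+ARb_0$, where $A$ is a large constant. Then $|b^{(m)}|\le C_mARw^{-m}$, so $T=\mathrm{id}+b$ is an increasing diffeomorphism. Put $y_j'=T^{-1}\tilde y_j$, so that $y_j'-y_j=\tilde y_j-y_j-b(y_j')$. For large $A$ we have $b(y_j')\ge4R$ when $K<|j|<K_1$. When $|j|>K_1$ we have $\chi_K(y_j')=0$, and so $b(y_j')\ge0$. Therefore
\begin{equation}\label{order}
y_j'\le y_j\quad(K<|j|<K_1),\qquad y_j'-y_j\le\tilde y_j-y_j\quad(|j|>K_1).
\end{equation}

\medskip
\noindent\emph{Step 2: Holley's criterion.} Let $f_1$ be the density of the image of $\tilde P$ under $T^{-1}$, and $f_2$ the density of $P$, both conditioned on the box $\max_i|x_i-i|\le2R+\|b\|_\infty$. This conditioning removes probability at most $K^{-10}$. The Holley--Preston theorem \cite{Hol,Pre} states that if
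\begin{equation}\label{holley}
f_1(x\wedge x')f_2(x\vee x')\ge f_1(x)f_2(x')\qquad\text{for all }x,x',
\end{equation}
then every bounded increasing function has an expectation under $f_1$ no larger than under $f_2$.

The sets $\{f_1>0\}$ and $\{f_2>0\}$ are convex. Suppose they contain $x$ and $x'$ respectively. By \eqref{order}, they then contain $x\wedge x'$ and $x\vee x'$ respectively. Join $x\wedge x'$ to $x$, and $x'$ to $x\vee x'$, by segments. Both segments have direction $(x-x')_+$, and the moving coordinates agree along them. So \eqref{holley} follows if
\begin{equation}\label{force}
\partial_i\log f_1(z)\le\partial_i\log f_2(z')\quad\text{whenever } z\le z',\ z_i=z_i',\ f_1(z)f_2(z')>0 .
\end{equation}

\medskip
\noindent\emph{Step 3: proof of \eqref{force}.} Write $x=z_i=z_i'$, so that $|x|\le K+w/4$. Put $z_j=y_j'$ and $z_j'=y_j$ for $K<|j|\le M$. With $L=\log(1+Db)$ we have the exact identity
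\[
\frac{T'(x)}{Tx-Ts}=\frac1{x-s}+\partial_xL(x,s).
\]
Let $\epsilon_K=A^2R^2w^{-2}\log K$. The Jacobian, the terms involving $U$ and $\tilde U$, and $\partial_xL(x,s)|_{s=x}$ all contribute $O(\epsilon_K)$. Hence
\begin{equation}\label{twosums}
\frac{\partial_i\log f_1(z)-\partial_i\log f_2(z')}\beta=\sum_{\substack{|j|\le M\\ j\ne i}}\frac{z_j-z_j'}{(x-z_j)(x-z_j')}+\sum_{|j|\le M}\partial_xL(x,z_j)+O(\epsilon_K).
\end{equation}

In the first sum every denominator is positive, because both configurations are ordered. The terms with $|j|<K_1$ are non-positive, by $z\le z'$ and \eqref{order}. This disposes of all the singular terms. For $|j|>K_1$ we have $|x-j|\ge3w$, while $z_j$ and $z_j'$ are within $CAR$ of $j$. By \eqref{order}, the first sum is therefore at most
\[
\int_{|s|>K_1}\frac{h(s)ds}{(x-s)^2}+O(\epsilon_K).
\]

For the second sum we use $|\partial_x^m\partial_s^nDb|\le CARw^{-m-n}(w+|x-s|)^{-1}$. Replacing the sum by the integral over $|s|<M+\frac12$ costs $O(\epsilon_K)$, and so does replacing $L$ by $Db$. Moreover
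\[
\partial_xDb(x,s)=\frac{b'(x)}{x-s}+\frac{b(s)-b(x)}{(s-x)^2}.
\]
Since $M=K^3$, the second sum equals $\Lambda b(x)+O(\epsilon_K)$.

By \eqref{harm} and \eqref{barrier}, the expression \eqref{twosums} is thus at most
\[
CRw\rho^{-2}-cARw^{1/4}\rho^{-5/4}+O(\epsilon_K),
\]
with $c,C$ independent of $A$. As $\rho\ge w$, half of the negative term absorbs the first term once $A$ is large. The other half has size at least $cK^{-13/12}$, whereas $\epsilon_K=K^{-4/3+o(1)}$. This proves \eqref{force}.

\medskip
\noindent\emph{Step 4: conclusion.} For $|x|\le2\sqrt K$ we have $b(x)=\tilde\sa-\sa+O(RK^{-1/12})$. If $\Psi$ is increasing, Steps 2 and 3 give
\[
\E_{\tilde P}\Psi(x-\tilde\sa)\le\E_P\Psi(Tx-\tilde\sa)+O(K^{-8})\le\E_P\Psi(x-\sa)+Cn_0RK^{-1/12}.
\]
Exchanging $P$ and $\tilde P$ gives the reverse bound. A general $\Psi$ is the difference of the increasing functions $\Psi+\sum_{|i|\le n_0}x_i$ and $\sum_{|i|\le n_0}x_i$.
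\end{proof}

\section{Factorization of local observables}\label{sec:factor}

We prove Proposition \ref{factor}. We may take $\ell=N^{\varepsilon_0}$, with $\varepsilon_0\le\kappa/400$. The particles are now labelled in increasing order.

\subsection{Conditional laws}
Let $t$ be one of the $t_j'$, or $t=0$ on the circle. Let $n$ be an integer within $2$ of $N\mu((-\infty,t])$, and put $x_i=N\psi(t)(\lambda_{n+i}-t)$. Since $M^2\le N$, on $\cE$ we have $|x_i-i|\le2R$ for $|i|\le2M$.

Condition on $(x_j)_{|j|>K}$. The conditional density has the form required of a window measure, with $y_j=x_j$ and, for $\lambda=\lambda_{n+i}$,
\[
\partial_iU=\frac\beta{N\psi(t)}\Big[\sum_{|j|>M}\frac1{\lambda-\lambda_{n+j}}-N\,\pv\!\int\frac{d\mu(s)}{\lambda-s}\Big].
\]
In the second term, the range $N\psi(t)|s-t|\le M$ contributes $O(NK/M+M)$, by the symmetry of that interval. On $\cE$, the remaining range matches the sum up to $O(NR/M)$. Hence $|\partial_iU|\le CK^{-2}$.

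On the circle, the kernel $1/x$ is replaced by $\frac12\cot\frac x2$. The same estimate applies, and replacing this kernel by $1/x$ for $|j|\le M$ adds only $O(M^2/N^2)$ to $\partial_iU$.

By \eqref{good} and Markov's inequality, the conditional law is therefore a window measure outside an event of probability $e^{-cR}$. This holds on both the line and the circle.

\subsection{The phase as a linear statistic}
Cut off $\mathcal P(0,\cdot)$ smoothly, over $K_1+w\le|s|\le K_1+2w$ and over $M/4\le|s|\le M/2$, and normalize. This gives an even probability density $\mathsf q$ with
\[
\sum_j|\mathsf q(j)-p_j|=O(K^{-1/6}),\qquad|\mathsf q^{(m-1)}(s)|\le C_m\big(w+||s|-K_1|\big)^{-m}\quad(m\ge1).
\]
Let $\mathsf Q(s)=\int_0^s\mathsf q$ and $\phi_t=\mathsf Q(N\psi(t)(\cdot-t))$. The function $\phi_t$ is $(w/N)$-tame, with centres $t\pm K_1/(N\psi(t))$.

The function $\mathsf Q$ is odd and equals $\pm\frac12$ for $\pm s\ge M/2$. On $\cE$, Taylor expansion around $x_j=j$ therefore gives
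\begin{equation}\label{phase}
X:=\sum_{i=1}^N\phi_t(\lambda_i)+n-\frac{N+1}2=\sum_{|j|\le M}\big(\mathsf Q(x_j)-\mathsf Q(j)\big)=\sa+O(RK^{-1/6}).
\end{equation}
In particular, replacing $n$ by $n+1$ increases the phase by $1+O(RK^{-1/6})$.

\subsection{Reduction to periodic functions of the phases}
Let $\Psi=\Theta(\sum_i\varphi(x_i))$ be a local observable, and let $\Psi^\circ$ be obtained by restricting the sum to $|i|\le4\ell$. On $\cE$ the two agree, even after a translation by at most $2\ell$. Fix one window measure $P_*$, with phase $\sa_*$, and put
\[
\cF(s)=\E_{P_*}\Psi^\circ(x-\sa_*+s),\qquad \epsilon_*=\ell RK^{-1/12}.
\]
The function $\cF$ is bounded by $1$ and $C\ell$-Lipschitz, and $R\epsilon_*\le N^{-\varepsilon_0}$. By Lemma \ref{comparison}, every window measure satisfies
\begin{equation}\label{Fphase}
\E_P\Psi^\circ(x+s)=\cF(\sa+s)+O(\epsilon_*).
\end{equation}

For $|s|\le\ell$, compute $\E_\T\Psi(x^0-X+s)$ using \eqref{phase} and \eqref{Fphase}. With the labelling centred at $n$, the result is $\cF(s)+O(\epsilon_*)$. With the labelling centred at $n+1$ and the same random variable $X$, it is $\cF(s+1)+O(\epsilon_*)$. Hence there is a bounded, $1$-periodic, $C\ell$-Lipschitz function $\cF^{\rm per}$ with
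\[
\cF(s)=\cF^{\rm per}(s)+O(R\epsilon_*),\qquad|s|\le3R .
\]
Rotation invariance now gives
\begin{equation}\label{circleavg}
\E_\T\Psi(x^0)=\int_0^1\E_\T\Psi(x^0+s)ds=\int_0^1\cF^{\rm per}(s)ds+O(R\epsilon_*).
\end{equation}

On the line, the central labels of the $p$ windows differ by at least $cN^\kappa\gg M$. So $\Psi_j^\circ$ and the phase of window $j$ do not involve the particles of any other window. Also $\delta$ is constant under each window measure. We may thus apply \eqref{Fphase} to one window at a time, and then use \eqref{phase}. The result is
\begin{equation}\label{lineavg}
\E\Big[e^{\bu\cdot\delta}\prod_j\Psi_j(x^{t_j'})\Big]=\E\Big[e^{\bu\cdot\delta}\prod_j\cF_j^{\rm per}(X_j)\Big]+O(R\epsilon_*).
\end{equation}

\subsection{Equidistribution of the phases}

\begin{lemma}\label{equi}
For $m\in\Z^p$ with $0<|m|\le N$ and bounded $\bu$,
\[
\big|\E e^{\bu\cdot\delta+2\pi\ii\sum_jm_jX_j}\big|\le CN^{-\kappa/\beta}+\tO(|m|^2/w).
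\]
\end{lemma}

\begin{proof}
Let $\phi=2\pi\sum_jm_j\phi_{t_j'}$, so that $\phi/|m|$ is $(w/N)$-tame. Let $\xi$ be given by \eqref{xi}. Put $\sigma^2=\frac2\beta\cL(\phi,\phi)$ and
\[
\mathcal O_s=\exp\big((\bu+\ii\fc(\phi))\cdot\delta+\ii s\nu(\tilde\phi)\big),\qquad0\le s\le1.
\]
The quantity to be bounded is $|\E\mathcal O_1|$. On $\cE$ we have $\partial_\xi\delta=0$. By \eqref{W}, \eqref{master} and \eqref{ongood}, we also have
\[
\frac{\mathcal W(\xi)}N=-\nu(\tilde\phi)+b_1+\tO(|m|/w),\qquad\frac{\partial_\xi\nu(\tilde\phi)}N=\sigma^2+\tO(|m|^2/w),
\]
where $b_1=(1-\frac\beta2)\int\xi'd\mu$ is real. Off $\cE$ these quantities are $O(N^C)$, so that event is negligible. The loop equation \eqref{loop} becomes
\[
\frac d{ds}\E\mathcal O_s=(\ii b_1-s\sigma^2)\E\mathcal O_s+\tO(|m|^2/w).
\]
It follows that $|\E\mathcal O_1|\le Ce^{-\sigma^2/2}+\tO(|m|^2/w)$.

It remains to bound $\sigma^2$ from below. Choose $j$ with $m_j\ne0$. For $CM/N\le r\le\frac14N^{-1+\kappa}$, the values of $U_\phi$ at $t_j'\pm r$ differ by $2\pi|m_j|\ge2\pi$. By the Cauchy--Schwarz inequality, the integral of $|\nabla U_\phi|^2$ over each of the two semicircles joining these points is at least $4\pi/r$. Since $M\le N^{3\kappa/10}$, formula \eqref{dirichlet} gives $\cL(\phi,\phi)\ge\kappa\log N$. Thus $e^{-\sigma^2/2}\le N^{-\kappa/\beta}$.
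\end{proof}

\begin{proof}[Proof of Proposition \ref{factor}]
In \eqref{lineavg}, replace each $\cF_j^{\rm per}$ by its Fej\'er mean of degree $\lceil\ell^3\rceil$. The error is $O(\ell^{-2}\log\ell)$. By Lemma \ref{equi}, the non-zero Fourier modes contribute at most
\[
C\ell^{3p}\big(N^{-\kappa/\beta}+\tO(\ell^6N^{-\kappa/15})\big).
\]
This is $O(N^{-\varepsilon_0})$ if $\varepsilon_0$ is small in terms of $\beta$, $\kappa$ and $p$. The zero mode is $\E e^{\bu\cdot\delta}\prod_j\int_0^1\cF_j^{\rm per}$, and \eqref{circleavg} identifies it with the claimed main term.
\end{proof}

\begin{thebibliography}{99}
\bibitem{AN} T. Assiotis and J. Najnudel, Moments of C$\beta$E field partition function, $\mathsf{Sine}_\beta$ correlations and stochastic zeta, arXiv:2602.08739.
\bibitem{BFG} F. Bekerman, A. Figalli and A. Guionnet, Transport maps for $\beta$-matrix models and universality, \emph{Comm. Math. Phys.} 338 (2015).
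\bibitem{BLS} F. Bekerman, T. Lebl\'e and S. Serfaty, CLT for fluctuations of $\beta$-ensembles with general potential, \emph{Electron. J. Probab.} 23 (2018).
\bibitem{BWW} N. Berestycki, C. Webb and M. D. Wong, Random Hermitian matrices and Gaussian multiplicative chaos, \emph{Probab. Theory Related Fields} 172 (2018).
\bibitem{BGR} R. M. Blumenthal, R. K. Getoor and D. B. Ray, On the distribution of first hits for the symmetric stable processes, \emph{Trans. Amer. Math. Soc.} 99 (1961).
\bibitem{BG} G. Borot and A. Guionnet, Asymptotic expansion of $\beta$ matrix models in the multi-cut regime, \emph{Forum Math. Sigma} 12 (2024); arXiv:1303.1045.
\bibitem{Bou} P. Bourgade, Extreme gaps between eigenvalues of Wigner matrices, \emph{J. Eur. Math. Soc.} 24 (2022).
\bibitem{BEY} P. Bourgade, L. Erd\H os and H.-T. Yau, Universality of general $\beta$-ensembles, \emph{Duke Math. J.} 163 (2014).
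\bibitem{BEYY} P. Bourgade, L. Erd\H os, H.-T. Yau and J. Yin, Fixed energy universality for generalized Wigner matrices, \emph{Comm. Pure Appl. Math.} 69 (2016).
\bibitem{BF} P. Bourgade and H. Falconet, Liouville quantum gravity from random matrix dynamics, arXiv preprint (2022).
\bibitem{BMP} P. Bourgade, K. Mody and M. Pain, Optimal local law and central limit theorem for $\beta$-ensembles, \emph{Comm. Math. Phys.} 390 (2022).
\bibitem{Cha} C. Charlier, Asymptotics of Hankel determinants with a one-cut regular potential and Fisher--Hartwig singularities, \emph{Int. Math. Res. Not.} (2019).
\bibitem{CFWW} C. Charlier, B. Fahs, C. Webb and M. D. Wong, Asymptotics of Hankel determinants with a multi-cut regular potential and Fisher--Hartwig singularities, arXiv:2111.08395.
\bibitem{CMNN} R. Chhaibi, P.-L. M\'eliot, J. Najnudel and A. Nikeghbali, Fisher--Hartwig asymptotics and critical moments for the circular beta ensemble, arXiv:2611.02205.
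\bibitem{DKM} P. Deift, T. Kriecherbauer and K. T.-R. McLaughlin, New results on the equilibrium measure for logarithmic potentials in the presence of an external field, \emph{J. Approx. Theory} 95 (1998).
\bibitem{DE} I. Dumitriu and A. Edelman, Matrix models for beta ensembles, \emph{J. Math. Phys.} 43 (2002).
\bibitem{EY} L. Erd\H os and H.-T. Yau, Gap universality of generalized Wigner and $\beta$-ensembles, \emph{J. Eur. Math. Soc.} 17 (2015).
\bibitem{FF} P. J. Forrester and N. E. Frankel, Applications and generalizations of Fisher--Hartwig asymptotics, \emph{J. Math. Phys.} 45 (2004).
\bibitem{FW} P. J. Forrester and S. O. Warnaar, The importance of the Selberg integral, \emph{Bull. Amer. Math. Soc.} 45 (2008).
\bibitem{Hol} R. Holley, Remarks on the FKG inequalities, \emph{Comm. Math. Phys.} 36 (1974).
\bibitem{IK} A. Its and I. Krasovsky, Hankel determinant and orthogonal polynomials for the Gaussian weight with a jump, \emph{Contemp. Math.} 458 (2008).
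\bibitem{Joh} K. Johansson, On fluctuations of eigenvalues of random Hermitian matrices, \emph{Duke Math. J.} 91 (1998).
\bibitem{Kel} A. Keles, Non-intersecting Brownian motions and Gaussian multiplicative chaos, arXiv preprint (2025).
\bibitem{Kiv} P. Kivimae, Gaussian multiplicative chaos for Gaussian orthogonal and symplectic ensembles, arXiv:2012.09969.
\bibitem{Kra} I. Krasovsky, Correlations of the characteristic polynomials in the Gaussian unitary ensemble or a singular Hankel determinant, \emph{Duke Math. J.} 139 (2007).
\bibitem{Pre} C. J. Preston, A generalization of the FKG inequalities, \emph{Comm. Math. Phys.} 36 (1974).
\bibitem{Shc} M. Shcherbina, Fluctuations of linear eigenvalue statistics of $\beta$ matrix models in the multi-cut regime, \emph{J. Stat. Phys.} 151 (2013); arXiv:1205.7062.
\bibitem{Shc2} M. Shcherbina, Change of variables as a method to study general $\beta$-models: bulk universality, \emph{J. Math. Phys.} 55 (2014).
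\bibitem{SF} B.-J. Shen and P. J. Forrester, Moments of characteristic polynomials for classical $\beta$ ensembles, arXiv:2502.07142.
\end{thebibliography}

\end{document}
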